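\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\CP}{\mathbb P}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\cores}{\operatorname{cores}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\divi}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The torsion order of intersections of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in characteristic not $2$, the torsion order of a very general $n$-dimensional Fano intersection of $r$ quadrics is divisible by $2^{\lfloor c\,r(r/n)^{2.59}\rfloor}$, for an absolute constant $c>0$. For large $r$, this rules out a decomposition of the diagonal, and unirational parametrizations of odd degree, up to dimension $r^{1.386}$.
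\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field. Its torsion order $\Tor(X)$ is the least positive integer $e$ such that $e$ times the diagonal decomposes in the Chow group of $X\times X$, see Section \ref{subsec:tor}. This number divides the degree of every dominant rational map $\CP^{\dim X}\dashrightarrow X$, and
\[
\text{stably rational}\quad\Longrightarrow\quad\text{retract rational}\quad\Longrightarrow\quad\Tor(X)=1 .
\]
Lower bounds for $\Tor(X)$ are thus a quantitative form of irrationality. The degeneration method of \cite{Voi15,CTP16} gives such bounds for hypersurfaces, and for complete intersections with an equation of large degree \cite{CL17,Sch19,Sch21a,LS24,LZ25}. Recently, Hotchkiss \cite{Hot26} and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ26} showed that very general hypersurfaces of degree at least five, respectively four, have $\Tor(X)>1$ in every positive dimension.

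Much less is known when all equations are quadratic. Let $X\subset\CP^{n+r}$ be a smooth intersection of $r$ quadrics. It is Fano exactly when $n\geq r$, and then $\Tor(X)$ divides $2^r$ by a result of Roitman \cite{Roi80}, cf.\ \cite{CL17}. If $n\geq r(r+1)/2-1$, then $X$ contains a linear space of dimension $r-1$, and projection from it shows that a general such $X$ is rational, cf.\ \cite{DM98}. The problem is to find out how large the torsion order of a very general $X$ is between these two bounds, and in particular whether it can be nontrivial when $n/r$ is large. Our main result shows that it can.

\begin{theorem}\label{thm:main}
For every $\beta>\log_2 6=2.584\ldots$ there is a constant $c>0$ with the following property. Let $k$ be an uncountable algebraically closed field with $\operatorname{char}k\neq2$, and let $n\geq r\geq1$. Then the torsion order of a very general intersection of $r$ quadrics in $\CP^{n+r}_k$ is divisible by $2^j$, where
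\[
j=\left\lfloor c\cdot r\cdot(r/n)^{\beta}\right\rfloor .
\]
\end{theorem}

If $n/r$ is bounded, then $j$ is proportional to $r$, as is the exponent in Roitman's upper bound. The number $j$ still tends to infinity when $n$ grows like a suitable power $r^a$ with $a>1$.

\begin{corollary}\label{cor:main}
Let $k$ be as above, let $r$ be sufficiently large and let $r\leq n\leq r^{1.386}$. A very general intersection of $r$ quadrics in $\CP^{n+r}_k$ has no decomposition of the diagonal and no unirational parametrization of odd degree. In particular, it is not retract rational.
\end{corollary}

Over the complex numbers, smooth intersections of three quadrics in $\CP^6$ are irrational by Beauville \cite{Bea77}. Stable irrationality of the very general member is due to Hassett--Tschinkel \cite{HT19} for $(r,n)=(3,3)$, to Hassett--Pirutka--Tschinkel \cite{HPT18} for $(r,n)=(3,4)$, to Nicaise--Ottem \cite[\S7]{NO22} for $r\geq3$ and $n\leq r+1$, and to Ottem \cite{Ott26} for $(r,n)=(4,6)$. Chatzistamatiou--Levine \cite{CL17} showed that Roitman's bound $2^r$ is attained by the generic intersection of quadrics over its field of definition, but that statement gives no information over the algebraic closure.

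The unramified classes used for hypersurfaces come from anisotropic forms $\sum a_iy_i^2$, whose coefficients $a_i$ are functions on a base variety. To express such a form by quadratic equations, one may introduce variables $y_i'=a_iy_i$ and write it as $\sum y_iy_i'$. This spends an equation on every variable, and so it cannot lead beyond dimensions linear in $r$.

\subsection{Method}
We replace the single anisotropic form by a system of quadratic forms with constant coefficients, together with a few linear forms whose coefficients vary.

\begin{definition}\label{def:system}
Let $k$ be an algebraically closed field. An anisotropic system in $b$ variables, with parameters $s_1,\dots,s_\nu$, consists of finitely many quadratic forms over $k$ and finitely many linear forms over $k[s_1^{\pm1},\dots,s_\nu^{\pm1}]$, all in the same $b$ variables, such that:
\begin{enumerate}
\item the linear forms are linearly independent at every point of $\mathbb G_m^\nu$;\label{item:indep}
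\item for any field $F\supset k$, any valuation $v$ of $F$ that is trivial on $k$, with value group $G$, and any $s\in(F^\ast)^\nu$ such that $v(s_1),\dots,v(s_\nu)$ are linearly independent in $G/2G$, the forms evaluated at $s$ have no common zero in $F^b\setminus\{0\}$.\label{item:aniso}
\end{enumerate}
The cost of the system is the number of its forms plus $3\nu+\sum_z|z|_1$, where $z\in\Z^\nu$ runs through the distinct exponents of the monomials $s^z$ that occur in the linear forms, and $|z|_1=\sum_i|z_i|$.
\end{definition}

The cost bounds the number of quadratic equations that we will need to write the system down, including those that define its coefficients. The main point of the paper is that it can be much smaller than $b$.

\begin{theorem}\label{thm:system}
For every $\gamma>\log6/\log12=0.721\ldots$ there is a constant $C\geq1$ such that, over any algebraically closed field and for any $b\geq1$, there is an anisotropic system in $b$ variables of cost at most $Cb^\gamma$.
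\end{theorem}

The variables are indexed by the points of a random lattice in a ball of large dimension. Each quadratic form collects the monomials $y_xy_{x'}$ with a given midpoint $(x+x')/2$. A valuation separates the variables according to the parity of their index, as in Springer's theorem \cite{Spr55}, and the saving comes from the fact that one quadratic form serves many parity classes at once.

To deduce Theorem \ref{thm:main}, we let the parameters of several such systems vary on a product of elliptic curves. This yields an affine intersection of quadrics $T$, which carries a cup product class of the kind used by Gabber in the appendix to \cite{CT02}. Anisotropy forces this class to vanish wherever a curve on $T$ goes to infinity. As in \cite{Sch19,Sch21a}, such a vanishing allows us to pair the class with zero-cycles, and we find a point of $T$ whose order in the Chow group is divisible by $2^j$. We only need the vanishing over finite extensions of one valued field.

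\begin{remark}
Our argument stops at the exponent $\log12/\log6=1.3868\ldots$. It says nothing about the remaining dimensions below $r(r+1)/2-1$, nor about characteristic $2$.
\end{remark}

\section{Notation and conventions}

\subsection{Conventions}
From now on, $k$ is algebraically closed. Outside Section \ref{sec:systems}, it is also uncountable and of characteristic not $2$. We prove Theorem \ref{thm:main} for all intersections of quadrics whose coefficients are algebraically independent over the prime field, and this is what we mean by very general.

Cohomology is \'etale cohomology. We fix an integer $j\geq1$ and a primitive $2^j$-th root of unity in $k$, and suppress Tate twists. For a scheme or field $Y$ over $k$, we put $H^i(Y):=H^i(Y,\Z/2^j)$.

\subsection{Torsion order}\label{subsec:tor}
For a smooth projective variety $X$, the torsion order is the least $e\geq1$ for which there is a relation
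\begin{equation}\label{eq:dec}
e\cdot[\Delta_X]=[z\times X]+[\Gamma]\in\CH_{\dim X}(X\times X),
\end{equation}
with $z$ a zero-cycle and $\Gamma$ a cycle whose support does not dominate the second factor. A decomposition of the diagonal is such a relation with $e=1$. Letting \eqref{eq:dec} act on zero-cycles shows that $e$ annihilates the degree zero part of $\CH_0(X_L)$ for every extension $L$ of the ground field, see \cite[\S1]{CL17}.

\subsection{Merkurjev's pairing}\label{subsec:pairing}
Let $B$ be a smooth projective variety over a field $K\supset k$, let $\alpha\in H^i(B)$ and let $F/K$ be a field extension. For a point $P$ of $B$ with values in a field, we write $\alpha(P)$ for the pullback of $\alpha$ to that field. For a zero-cycle $z=\sum n_PP$ on $B_F$, put
\[
\langle z,\alpha\rangle:=\sum n_P\cores_{\kappa(P)/F}\alpha(P)\in H^i(F).
\]
This depends only on the class of $z$ in $\CH_0(B_F)$, see \cite{Mer08} or \cite[\S5]{Sch21b}.

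\subsection{A valued field}\label{subsec:field}
Given $\mu\geq1$, choose real numbers $\theta_1,\dots,\theta_\mu\in(0,1)$ such that $1,\theta_1,\dots,\theta_\mu$ are linearly independent over $\Q$, and let $G:=\Q\oplus\bigoplus_i\Z\theta_i\subset\R$. We consider the fields of Hahn series
\begin{equation}\label{eq:F}
K:=k((t^\Q))\ \subset\ F:=k((t^G)).
\end{equation}
The field $K$ is algebraically closed, and $F$ is henselian with residue field $k$ and value group $G$.

\begin{lemma}\label{lem:cup}
Let $F'/F$ be a finite extension, with value group $G'$.
\begin{enumerate}
\item The valuation induces an isomorphism $H^1(F',\Z/2)\simeq G'/2G'$, and this group has rank $\mu$.
\item Let $a_1,\dots,a_\mu\in H^1(F')$ and let $\ell$ be the codimension of the span of their images in $H^1(F',\Z/2)$. Then $a_1\cup\dots\cup a_\mu$ is zero if $\ell\geq j$, and it has order $2^j$ if $\ell=0$.
\end{enumerate}
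\end{lemma}

\begin{proof}
The field $F'$ is henselian with residue field $k$, so all units of its valuation ring are $2^j$-th powers. Since $G$ has finite index in the torsion-free group $G'$, we have $G'\simeq\Q\oplus\Z^\mu$. Kummer theory then gives the first item, and also $H^1(F')\simeq G'/2^jG'\simeq(\Z/2^j)^\mu$.

By ramification theory \cite[\S5.3]{EP05}, the absolute Galois group of $F'$ surjects onto $\Z_2^\mu$, with a kernel of odd supernatural order. Hence $H^\ast(F')=H^\ast(\Z_2^\mu,\Z/2^j)$ is the exterior algebra on $H^1(F')$. The product $a_1\cup\dots\cup a_\mu$ is therefore $\det(A)$ times a generator of $H^\mu(F')\simeq\Z/2^j$, where $A$ is an integer matrix that expresses the $a_i$ in a basis. Exactly $\ell$ elementary divisors of $A$ are even, which proves the second item.
\end{proof}

\section{Chow-theoretic obstruction: affine special fibres}

We use the following form of the specialization method. Its proof enlarges the residue field and lifts a point from the smooth locus of the special fibre, as in \cite[\S3]{PS23}. Working with an open piece of the special fibre, with no condition on the rest, follows \cite{LS24,LZ25}.

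\begin{proposition}\label{prop:sp}
Let $K\supset k$ be algebraically closed, let $n\geq1$ and let $T\subset\A^{n+r}_K$ be the zero scheme of polynomials $f_1,\dots,f_r$ of degree at most two. Let $F/K$ be a field extension and let $P\in T(F)$ be a point at which the Jacobian matrix of the $f_i$ has rank $r$. If a very general intersection $X\subset\CP^{n+r}_k$ of $r$ quadrics has finite torsion order $e$, then $e\cdot[P]=0$ in $\CH_0(T_F)$.
\end{proposition}

\begin{proof}
As $k$ is uncountable, there are polynomials $g_1,\dots,g_r$ of degree two over $k$ whose coefficients are algebraically independent over the field generated by the coefficients of the $f_i$. Let $X'\subset\CP^{n+r}$ be defined over $K((\tau))$ by the homogenizations of the $f_i+\tau g_i$. Its coefficients are algebraically independent over the prime field, and in particular $X'$ is smooth of dimension $n$.

The relation \eqref{eq:dec} for $X$ is defined over a finitely generated subfield of $k$. We embed that subfield into an algebraic closure of $K((\tau))$ so that the coefficients of $X$ go to those of $X'$. This shows that $X'$ satisfies \eqref{eq:dec} over a finite extension $K((\varpi))$ of $K((\tau))$. Enlarging this extension, we may assume that $X'$ has a rational point on the hyperplane at infinity. Let $U$ be the complement of that hyperplane in $X'_{F((\varpi))}$. Every class in $\CH_0(U)$ is then the restriction of a class of degree zero, and so $e\cdot\CH_0(U)=0$.

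Let $\mathcal U$ be the closure of $U$ in affine space over $F[[\varpi]]$. Its special fibre is a closed subscheme of $T_F$. Fulton's specialization map \cite[\S20.3]{Ful98}, followed by pushforward, is thus a homomorphism $\CH_0(U)\to\CH_0(T_F)$. By Hensel's lemma, $P$ lifts to a solution of the equations $f_i+\tau g_i=0$ in $F[[\varpi]]$. Hence $[P]$ lies in the image of this homomorphism, and the proposition follows.
\end{proof}

\section{Anisotropic systems of small cost}\label{sec:systems}

This section proves Theorem \ref{thm:system}. A parity class of a set $W\subset\Z^\nu$ is a nonempty intersection of $W$ with a coset of $2\Z^\nu$. A midpoint of a set $S$ is a point $(x+x')/2$ with $x,x'\in S$.

\subsection{A preliminary lemma}
We need a lattice whose points do not accumulate in any ball. The proof is the linear independence argument of Zyablov--Pinsker \cite{ZP81} from the theory of list decoding; see \cite{ZV22} for its use with lattices.

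\begin{lemma}\label{lem:lattice}
Let $\eps>0$. There is a constant $\sigma\geq1$ with the following property. For $x\in\R^\nu$ with Euclidean norm $|x|$, put
\[
\|x\|:=\frac{|x|}{\sigma\sqrt\nu}\qquad\text{and}\qquad B(x,\rho):=\{x'\in\R^\nu\mid\|x'-x\|^2\leq\rho\}.
\]
Then for all large $\nu$, there are a subgroup $\Lambda\subset\Z^\nu$ of odd index and a point $o\in\R^\nu$ such that
\begin{align}
|\Lambda\cap B(x,\rho)|&\leq2^{\eps\nu}\max(1,\rho)^{\nu/2}\quad\text{for all }x\in\R^\nu,\ 0\leq\rho\leq12,\label{eq:upper}\\
|\Lambda\cap B(o,12)|&\geq2^{-\eps\nu}12^{\nu/2}.\label{eq:lower}
\end{align}
\end{lemma}

\begin{proof}
Choose $\sigma\geq1$ with $1+1/\sigma\leq2^{\eps/4}$, and let $V\geq1$ be the volume of $B(0,1)$. Let $q$ be a prime with $\nu<q\leq2\nu$ and let $a$ be the least integer with $q^a\geq2^{\eps\nu/2}V$. We take for $\Lambda$ the kernel of a uniformly random homomorphism $\Z^\nu\to\mathbb F_q^a$. Its index is odd and at most $q^a\leq2^{\eps\nu}V$. The average of $|\Lambda\cap B(o,12)|$ over $o\in\R^\nu/\Lambda$ is $12^{\nu/2}V/[\Z^\nu:\Lambda]$, and so \eqref{eq:lower} holds for some $o$.

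For $x\in\{0,\dots,q-1\}^\nu$ and $\rho\in[1,12]\cap\frac1\nu\Z$, let $A(x,\rho)$ be the set of integer points at Euclidean distance at most $\sigma\sqrt{\rho\nu}+\sqrt\nu/2$ from $x$. The unit cubes centred at these points lie in a ball of radius $(1+1/\sigma)\sigma\sqrt{\rho\nu}$, so that
\[
|A(x,\rho)|\leq2^{\eps\nu/4}V\rho^{\nu/2}.
\]
We split each $A(x,\rho)$ into at most $\lceil\rho^{\nu/2}\rceil$ parts of size at most $2\cdot2^{\eps\nu/4}V$. There are $2^{O(\nu\log\nu)}$ parts in total. Each has diameter $O(\sqrt\nu)<q$ and hence injects into $\mathbb F_q^\nu$.

Let $l:=\lceil(\log\nu)^2\rceil$. Given $l$ points that are linearly independent modulo $q$, the probability that all of them lie in $\Lambda$ is $q^{-al}$. A given part therefore contains $l$ such points of $\Lambda$ with probability at most $(2\cdot2^{-\eps\nu/4})^l$. For large $\nu$, we can thus choose $\Lambda$ so that this happens for no part. Every part then contains fewer than $q^l=2^{o(\nu)}$ points of $\Lambda$.

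Finally, consider any ball $B(x,\rho)$ with $\rho\leq12$. Up to a translation by $q\Z^\nu\subset\Lambda$, its integer points lie in some $A(x',\rho')$ with $\rho'\leq\max(1,\rho)+1/\nu$. So it contains at most $4q^l\max(1,\rho)^{\nu/2}$ points of $\Lambda$, which proves \eqref{eq:upper}.
\end{proof}

Since $\Lambda$ has odd index, $\Lambda\cap2\Z^\nu=2\Lambda$. A subset $S$ of a parity class of $\Lambda$ thus lies in a coset of $2\Lambda$. Its midpoints lie in $\Lambda$, and \eqref{eq:upper} gives
\begin{equation}\label{eq:coset}
|S\cap B(x,\rho)|\leq2^{\eps\nu}\max(1,\rho/4)^{\nu/2}\quad\text{for all }x\in\R^\nu,\ 0\leq\rho\leq12 .
\end{equation}

\subsection{Sets with many common midpoints}

\begin{proposition}\label{prop:midpoints}
Let $\delta>0$. For all large $\nu$, there are finite sets $W,D,Z\subset\Z^\nu$ and a positive integer $h$ with the following properties.
\begin{enumerate}
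\item We have $|W|\geq2^{-\delta\nu}12^{\nu/2}$, while each of the numbers $|D|$, $2^\nu h$ and $\sum_{z\in Z}|z|_1$ is at most $2^{\delta\nu}6^{\nu/2}$.\label{item:sizes}
\item Every parity class $W_\chi$ of $W$ is contained in $x_\chi+2Z$ for some $x_\chi\in\Z^\nu$.\label{item:Z}
\item Every subset $S$ of a parity class of $W$ with $|S|>h$ has at least $|S|$ midpoints in $D$.\label{item:expand}
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\eps>0$, small compared with $\delta$ and such that $1/\eps$ is an integer, and apply Lemma \ref{lem:lattice}. Constants implied by $O(\eps)$ are absolute, and $\nu$ is large in terms of $\eps$. We put
\[
W_0:=\Lambda\cap B(o,12),\qquad Z:=\Lambda\cap B(0,6+\eps),\qquad h:=\left\lceil2^{\delta\nu/2}(3/2)^{\nu/2}\right\rceil .
\]
Every $z\in Z$ has $|z|_1\leq3\sigma\nu$. Together with \eqref{eq:upper}, this gives the bound on $Z$ in item (\ref{item:sizes}), and the bound on $h$ is clear. We will repeatedly use that points $x_1,\dots,x_p\in B(o,12)$ with barycentre $\bar x$ satisfy
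\begin{equation}\label{eq:variance}
\frac1{p^2}\sum_{i<i'}\|x_i-x_{i'}\|^2=\frac1p\sum_i\|x_i-\bar x\|^2\leq12 .
\end{equation}

\medskip\noindent\textbf{Step 1.} We define $W$.

By \eqref{eq:variance}, each parity class of $W_0$ contains a point $x_\chi$ such that $\|x-x_\chi\|^2$ has average at most $24$ over that class. By Markov's inequality, a proportion of at least $\eps/(6+\eps)$ of the class satisfies $\|x-x_\chi\|^2\leq24+4\eps$, that is, $x\in x_\chi+2Z$. Let $W$ consist of these points, for all classes. Then item (\ref{item:Z}) holds, and the lower bound on $|W|$ follows from \eqref{eq:lower}.

\medskip\noindent\textbf{Step 2.} Let $S$ be as in item (\ref{item:expand}). We call a pair $(x,x')\in S^2$ close if $\|x-x'\|^2<12$, far if $\|x-x'\|^2>24+4\eps$, and balanced otherwise. We claim that the proportion of balanced pairs is bounded below by a positive number that depends only on $\eps$.

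Let $p:=1+6/\eps$. There are no $p$ pairwise far points in $S$, because the left hand side of \eqref{eq:variance} would exceed $(12+2\eps)(p-1)/p=12$. If $x_1,\dots,x_p$ are pairwise close, then \eqref{eq:variance} gives an index $i$ with $\|x_i-\bar x\|^2\leq6(p-1)/p$. Denoting the barycentre of the other $p-1$ points by $\bar x'$, we get
\begin{equation}\label{eq:close}
\|x_i-\bar x'\|^2=\frac{p^2}{(p-1)^2}\|x_i-\bar x\|^2\leq6+\eps .
\end{equation}

Let $R$ be the Ramsey number $R(p,p)$, and pick $R$ independent, uniformly distributed points of $S$. If no two of them form a balanced pair, then $p$ of them are pairwise close, and so \eqref{eq:close} holds for one of the points and the barycentre of $p-1$ others. For each choice of these indices, \eqref{eq:coset} bounds the probability of \eqref{eq:close} by
\[
2^{O(\eps)\nu}(3/2)^{\nu/2}/h\leq2^{-\delta\nu/4}.
\]
As $R$ does not depend on $\nu$, a balanced pair occurs with probability at least $1/2$. The proportion of balanced pairs is therefore at least $1/R^2$, as claimed.

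\medskip\noindent\textbf{Step 3.} We count the midpoints of $S$.

Let $I:=\{3,3+\eps,3+2\eps,\dots,6\}$. By Step 2, there is some $\zeta=\zeta(S)\in I$ such that at least $2^{-\eps\nu}|S|^2$ pairs satisfy
\[
\zeta\leq\tfrac14\|x-x'\|^2\leq\zeta+\eps .
\]
By the parallelogram law, the midpoint $d$ of such a pair lies in $B(o,12-\zeta)$. For given $d$, the pair is determined by $x$, which lies in $S\cap B(d,\zeta+\eps)$. By \eqref{eq:coset}, the number of midpoints of $S$ in $\Lambda\cap B(o,12-\zeta)$ is thus at least
\begin{equation}\label{eq:midpoints}
2^{-O(\eps)\nu}\,|S|^2\max(1,\zeta/4)^{-\nu/2}.
\end{equation}

\medskip\noindent\textbf{Step 4.} We define $D$.

For $\zeta\in I$, let $D_\zeta$ contain each point of $\Lambda\cap B(o,12-\zeta)$ independently with probability $(6/(12-\zeta))^{\nu/2}\leq1$, and let $D:=\bigcup_{\zeta\in I}D_\zeta$. By \eqref{eq:upper}, the expected size of $D$ is at most $|I|\,2^{\eps\nu}6^{\nu/2}$. So the bound on $|D|$ in item (\ref{item:sizes}) holds with probability tending to one.

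For $3\leq\zeta\leq6$, we have
\[
(12-\zeta)\cdot\max(1,\zeta/4)\leq9 .
\]
Hence, by \eqref{eq:midpoints} and since $|S|>h$, the expected number of midpoints of $S$ in $D_{\zeta(S)}$ is at least
\[
2^{-O(\eps)\nu}|S|^2(2/3)^{\nu/2}\geq2^{\delta\nu/4}|S| .
\]
By Chernoff's inequality, a binomial random variable with mean $M$ is at most $M/2$ with probability at most $\exp(-M/8)$. The probability that item (\ref{item:expand}) fails for some $S$ is therefore at most
\[
\sum_{i>h}|W|^i\exp\left(-2^{\delta\nu/4}\,i/8\right).
\]
This tends to zero, because $|W|=2^{O(\nu)}$. A set $D$ with the required properties thus exists, and the proposition is proved.
\end{proof}

\subsection{Proof of Theorem \ref{thm:system}}

\begin{proof}[Proof of Theorem \ref{thm:system}]
Choose $0<\delta<1$ with $2^\delta\sqrt6\leq(2^{-\delta}\sqrt{12})^\gamma$. Let $\nu_0\geq1$ be such that Proposition \ref{prop:midpoints} applies to all $\nu\geq\nu_0$, and take the least $\nu\geq\nu_0$ with $2^{-\delta\nu}12^{\nu/2}\geq b$. Then $2^{\delta\nu}6^{\nu/2}=O(b^\gamma)$. Items (\ref{item:Z}) and (\ref{item:expand}) of the proposition pass to subsets of $W$, and so we may shrink $W$ to have exactly $b$ elements. We use variables $y_x$ with $x\in W$, and write $x=x_\chi+2z(x)$ with $z(x)\in Z$ for $x\in W_\chi$.

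For $d\in D$, consider the quadratic form
\[
Q_d:=\sum_{x+x'=2d}c_{x,x'}\,y_xy_{x'},
\]
where the sum runs over unordered pairs in $W$ and the constants $c_{x,x'}\in k$ are general. The two indices of each monomial have the same parity, so $Q_d=\sum_\chi Q_{d,\chi}$, where $Q_{d,\chi}$ involves only the variables indexed by $W_\chi$.

We claim that the cone $Y_\chi\subset\A^{W_\chi}$ defined by the forms $Q_{d,\chi}$, $d\in D$, has dimension at most $h$. It suffices to check this on the torus of points with a given support $S\subset W_\chi$, and we may assume $|S|>h$. At a point of this torus, each midpoint $d\in D$ of $S$ imposes a nontrivial linear condition on the constants, and different $d$ involve disjoint sets of constants. By item (\ref{item:expand}), there are at least $|S|$ such conditions. The incidence variety of points and constants has therefore at most the dimension of the space of constants, and so its general fibre over that space is finite or empty. This proves the claim.

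Consequently, there are $\min(h,|W_\chi|)$ independent linear forms $\sum_{x\in W_\chi}\lambda_{i,x}y_x$ over $k$ whose only common zero on $Y_\chi$ is the origin. This remains true over every extension of $k$. Our system consists of the forms $Q_d$ and of the linear forms
\[
L_{\chi,i}:=\sum_{x\in W_\chi}\lambda_{i,x}\,s^{z(x)}y_x .
\]
Item (\ref{item:indep}) of Definition \ref{def:system} holds by construction, and the cost is at most
\[
|D|+2^\nu h+3\nu+\sum_{z\in Z}|z|_1=O(b^\gamma).
\]

Now let $F$, $v$, $G$ and $s$ be as in item (\ref{item:aniso}) of Definition \ref{def:system}, and suppose that $y\in F^W$ is a nonzero common zero. Put
\[
w(x):=v(s^xy_x^2)\in G\cup\{\infty\},
\]
and let $x_0\in W_\chi$ be a point where $w$ is minimal. Since the $v(s_i)$ are independent modulo $2G$, a finite value $w(x)$ determines the parity of $x$. Hence
\begin{equation}\label{eq:strict}
w(x)>w(x_0)\quad\text{for all }x\notin W_\chi .
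\end{equation}
For $x\in W_\chi$, let $\eta_x:=s^{z(x)-z(x_0)}y_x/y_{x_0}$. Then $2v(\eta_x)=w(x)-w(x_0)\geq0$ and $\eta_{x_0}=1$, so that $\eta$ has a nonzero reduction $\bar\eta$ over the residue field. The equations $L_{\chi,i}=0$ give $\sum_x\lambda_{i,x}\bar\eta_x=0$.

We multiply the equation $Q_d(y)=0$ by $s^{d-x_0}y_{x_0}^{-2}$. A monomial $y_xy_{x'}$ turns into an element of valuation $\frac12(w(x)+w(x'))-w(x_0)$. This element equals $\eta_x\eta_{x'}$ if $x,x'\in W_\chi$, and it reduces to zero otherwise, by \eqref{eq:strict}. Thus $Q_{d,\chi}(\bar\eta)=0$ for all $d\in D$. This contradicts the choice of the $\lambda_{i,x}$ and completes the proof.
\end{proof}

\section{Very general intersections of quadrics have large torsion order}

\subsection{Overview}
Let $\beta>\log_26$ and put $\gamma:=\beta/(1+\beta)$, so that $\log6/\log12<\gamma<1$. Let $C$ be the constant from Theorem \ref{thm:system} and put $c:=(6C)^{-1-\beta}$. We fix $n\geq r$ and let $j$ be as in Theorem \ref{thm:main}. We may assume $j\geq1$, and we note that $j\leq r\leq n$.

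Let $b:=\lceil2n/j\rceil\leq3n/j$, and fix an anisotropic system in $b$ variables of cost at most $Cb^\gamma$, with $\nu\geq1$ parameters. We will use $J:=2j-1$ copies of it, with separate parameters. Their total cost is at most
\begin{equation}\label{eq:cost}
2jC(3n/j)^\gamma\leq6C\,j^{1-\gamma}n^\gamma\leq6C\,c^{1-\gamma}r=r .
\end{equation}
The copies will be arranged so that any escape to infinity produces a nontrivial zero of at least $j$ of them. Each of these contributes a factor $2$ to the determinant in the proof of Lemma \ref{lem:cup}.

\subsection{An affine intersection of quadrics}
Let $\mu:=J\nu$ and let $K\subset F$ be the fields from \eqref{eq:F}. Consider the elliptic curve
\[
E:\quad w^2=s(s-1)(s-t)
\]
over $K$, and let $E^\circ\subset E$ be the complement of the two points where $s$ is zero or infinite. We put $B:=E^\mu$ and $B^\circ:=(E^\circ)^\mu$. The functions $s_1,\dots,s_\mu$ on $B^\circ$ are divided into $J$ groups of size $\nu$, which serve as the parameters of the $J$ copies of our system.

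For $s=t^{\theta_i}$, the element $s(s-1)(s-t)=-s^2(1-s)(1-t/s)$ is a square in $F$, since $0<\theta_i<1$. There is thus a point
\[
P_0\in B^\circ(F)\quad\text{with}\quad s_i(P_0)=t^{\theta_i}\ \text{ for }i=1,\dots,\mu .
\]

The curve $E^\circ$ is defined in $\A^4$ by the three equations
\[
ss'=1,\qquad u=s^2,\qquad w^2=(s-t)(u-s).
\]
For each copy of the system and each nonconstant monomial $s^z$ in its linear forms, we adjoin at most $|z|_1$ further coordinates, the last of which is $s^z$. Each new coordinate is defined by one equation, as the product of an earlier coordinate with some $s_i$ or $s_i'$. This presents $B^\circ$ as the zero scheme of $r_1$ quadratic polynomials in $\A^{r_1+\mu}_K$, for some $r_1\geq3\mu$. Their Jacobian matrix has rank $r_1$ everywhere on $B^\circ$.

Let $r_2$ be the total number of forms in the $J$ copies. By \eqref{eq:cost}, we have $r_1+r_2\leq r$. We add $m:=n+r-r_1-\mu$ coordinates $y=(y_1,\dots,y_m)$. Since $\mu\leq r\leq n$,
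\begin{equation}\label{eq:m}
r-r_1\leq m\leq2n\leq jb .
\end{equation}

Choose general linear maps $\pi_1,\dots,\pi_J\colon k^m\to k^b$. We define $T\subset B^\circ\times\A^m$ by the following $r-r_1$ equations:
\begin{itemize}
\item $L(\pi_iy)=0$, for each $i$ and each linear form $L$ of the $i$-th copy;
\item $Q(\pi_iy)+M_{i,Q}(y)=0$, for each $i$ and each quadratic form $Q$ of the $i$-th copy, where $M_{i,Q}$ is a general linear form over $k$;
\item $r-r_1-r_2$ general homogeneous linear equations in $y$ over $k$.
\end{itemize}
Thus $T\subset\A^{n+r}_K$ is the zero scheme of $r$ polynomials of degree at most two. It contains the $F$-point $P:=(P_0,0)$.

\begin{lemma}\label{lem:general}
The Jacobian matrix of the equations of $T$ has rank $r$ at $P$. Moreover, every nonzero vector $\eta$ with $m$ entries in an extension of $k$ satisfies $\pi_i\eta\neq0$ for at least $j$ indices $i$.
\end{lemma}

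\begin{proof}
The equations of $B^\circ$ do not involve $y$. For the first assertion, it thus suffices to see that the parts of the other $r-r_1$ equations which are linear in $y$ are independent at $P_0$. This is an open condition on the maps $\pi_i$ and on the general linear forms. At $P_0$, the linear forms of each copy are independent, so that a suitable $\pi_i$ over $F$ turns them into any prescribed linear forms in $y$. As $r-r_1\leq m$, the condition can be satisfied over $F$. It then holds for a general choice over $k$, because $k$-points are Zariski dense in affine space over $F$.

By \eqref{eq:m}, any $j$ of the general maps $\pi_i$ are jointly injective. At most $j-1$ of the $2j-1$ maps can therefore vanish on $\eta$.
\end{proof}

\subsection{Main result}
The divisor of $s$ on $E$ is divisible by two, and so $s$ defines a class in $H^1(E,\Z/2)$. Since $K$ is algebraically closed, this class lifts to some $a\in H^1(E)$. We put
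\[
\alpha:=\operatorname{pr}_1^\ast a\cup\dots\cup\operatorname{pr}_\mu^\ast a\in H^\mu(B).
\]
For a finite extension $F'/F$ and a point $P'\in B^\circ(F')$, the class $(\operatorname{pr}_i^\ast a)(P')$ reduces modulo $2$ to the Kummer class of $s_i(P')$. By Lemma \ref{lem:cup}, the latter is identified with $v(s_i(P'))\in G'/2G'$. In particular, the same lemma shows that
\begin{equation}\label{eq:order}
\alpha(P_0)\in H^\mu(F)\quad\text{has order }2^j .
\end{equation}

\begin{proposition}\label{prop:hom}
Let $f\colon T_F\to B_F$ be the projection. The map $z\mapsto\langle f_\ast z,\alpha\rangle$ on zero-cycles of $T_F$ descends to a homomorphism $\CH_0(T_F)\to H^\mu(F)$.
\end{proposition}

\begin{proof}
Let $Y^\circ$ be the normalization of a closed integral curve in $T_F$, let $Y$ be its regular projective model and let $g\in F(Y)^\ast$. We have to show that the pushforward of $\divi(g)|_{Y^\circ}$ to $B_F$ pairs to zero with $\alpha$. The map $Y^\circ\to B_F$ extends to a morphism $\varphi\colon Y\to B_F$, and by Section \ref{subsec:pairing},
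\[
\sum_{\xi\in Y}\ord_\xi(g)\cdot\cores_{\kappa(\xi)/F}\alpha(\varphi(\xi))=\langle\varphi_\ast\divi(g),\alpha\rangle=0 .
\]
Here $\xi$ runs through the closed points, and $\varphi(\xi)$ is regarded as a point of $B$ with values in $F':=\kappa(\xi)$. It thus suffices to prove that $\alpha(\varphi(\xi))=0$ for every $\xi\in Y\setminus Y^\circ$.

\medskip\noindent\textbf{Case 1.} The point $\varphi(\xi)$ does not lie in $B^\circ$.

Then one of its components is a $K$-point of $E$. The class $a$ vanishes at that point, since $K$ is algebraically closed. Hence $\alpha(\varphi(\xi))=0$.

\medskip\noindent\textbf{Case 2.} The point $\varphi(\xi)$ lies in $B^\circ$.

The curve $Y^\circ$ is finite over $\A^{n+r}_F$, and so some coordinate has a pole at $\xi$. The coordinates of $B^\circ$ are regular there, so the vector $y$ has a pole, say of order $e>0$. Let $\varpi$ be a uniformizer at $\xi$ and let $\eta\in(F')^m\setminus\{0\}$ be the value of $\varpi^ey$ at $\xi$. Multiplying the first two groups of equations of $T$ by $\varpi^e$ and $\varpi^{2e}$, respectively, we see that each $\pi_i\eta$ is a zero of the $i$-th copy of the system, with parameters evaluated at $\varphi(\xi)$.

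By Lemma \ref{lem:general}, this zero is nontrivial for at least $j$ copies. For each of them, item (\ref{item:aniso}) of Definition \ref{def:system} shows that the valuations of its $\nu$ parameters are linearly dependent in $G'/2G'$. The $j$ relations so obtained involve disjoint sets of parameters. The $\mu$ classes $v(s_i(\varphi(\xi)))$ therefore span a subspace of codimension at least $j$, and Lemma \ref{lem:cup} gives $\alpha(\varphi(\xi))=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X\subset\CP^{n+r}_k$ be a very general intersection of $r$ quadrics. Its torsion order $e$ is finite, since $n\geq r$. By Lemma \ref{lem:general} and Proposition \ref{prop:sp}, we have $e\cdot[P]=0$ in $\CH_0(T_F)$. The homomorphism of Proposition \ref{prop:hom} sends $[P]$ to $\alpha(P_0)$, which has order $2^j$ by \eqref{eq:order}. Hence $2^j$ divides $e$.
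\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Take $\beta=2.59$. As $0.386\cdot2.59<1$, the number $j$ in Theorem \ref{thm:main} is positive for $r\leq n\leq r^{1.386}$ and $r$ large. So the torsion order is even. The corollary follows, because the torsion order divides the degree of any unirational parametrization and equals one for retract rational varieties, see \cite[\S7]{Sch21b}.
\end{proof}

\end{document}
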